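\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ms}{\mathscr}
\newcommand{\mf}{\mathfrak}
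\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Fbar}{\overline{\mathbf{F}}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\KK}{\mathrm{K3}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wL}{\widetilde{L}}
\newcommand{\wM}{\widetilde{M}}

\title[Smooth lifts of O'Grady's moduli spaces]{Smooth lifts of O'Grady's moduli spaces to characteristic 0}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that O'Grady's two exceptional types of hyperk\"ahler manifolds are connected to Beauville's two series through characteristic 2. A single normal projective tenfold in characteristic 2 has smooth lifts of types $\KK^{[5]}$ and $\OG10$, and a single normal projective sixfold has smooth lifts of types $\Kum_3$ and $\OG6$. More generally, a moduli space of semistable sheaves on a K3 surface in characteristic $p$ lifts to a hyperk\"ahler manifold when its Mukai vector has positive rank, positive square, and divisibility a power of $p$, and the polarization is generic. The corresponding singular complex varieties have no smoothing, apart from O'Grady's tenfold. Along the way we prove that these moduli spaces are normal and commute with reduction modulo $p$, for every $p$.
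\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold whose holomorphic 2-forms are the multiples of one symplectic form. The known deformation types are Beauville's series $\KK^{[n]}$ and $\Kum_n$, of dimension $2n$ \cite{Bea83}, and O'Grady's exceptional types $\OG10$ and $\OG6$ \cite{OG99,OG03}. We will show that each exceptional type is joined to a member of one of the series by a degeneration in mixed characteristic.

\begin{theorem}\label{thm:main}
Let $k=\Fbar_2$. There exist a normal projective variety $Y$ of dimension $10$ over $k$, an ample line bundle $\Theta$ on $Y$, a DVR $R$ finite over $W(k)$, and two polarized flat projective $R$-schemes with special fiber $(Y,\Theta)$, whose geometric generic fibers are hyperk\"ahler manifolds of types $\KK^{[5]}$ and $\OG10$ respectively. The same holds in dimension $6$ for the types $\Kum_3$ and $\OG6$.
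\end{theorem}

The two smooth lifts of $Y$ have different Betti numbers. In dimension 10 they have $b_2=23$ and $b_2=24$, and in dimension 6 they have $b_2=7$ and $b_2=8$. Nothing of this kind happens for a complex projective variety with symplectic singularities. Namikawa \cite{Nam01,Nam06} showed that all smoothings of such a variety are deformation equivalent, and this is a standard way to recognize the type of a hyperk\"ahler manifold \cite{KLSV18}.

Let us say that two deformation types \emph{meet in characteristic $p$} if some polarized normal projective variety over $\Fbar_p$ has polarized lifts of both types. Letting $p$ vary, this generates an equivalence relation on the set of all deformation types, which we call \emph{arithmetic equivalence}.

\begin{corollary}\label{cor:two classes}
In each dimension $2n\geq4$, the known hyperk\"ahler manifolds lie in exactly two arithmetic equivalence classes, those of $\KK^{[n]}$ and $\Kum_n$.
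\end{corollary}

R\'ios Ortiz \cite{RO24} computed the Riemann--Roch polynomials of $\OG10$ and $\OG6$, and found that they agree with those of $\KK^{[5]}$ and $\Kum_3$. Theorem \ref{thm:main} explains this coincidence by the constancy of the Hilbert polynomial in a flat family.

The tenfold $Y$ is O'Grady's moduli space of semistable sheaves of rank 2 with $c_1=0$ and $c_2=4$, on any K3 surface over $\Fbar_2$. Its lift of type $\KK^{[5]}$ is an instance of a construction which works at every prime. We say that a Mukai vector $v$ has \emph{type} $(m,d)$ if $v=mw$ with $m\geq1$, $w$ primitive, and $w^2=2d>0$. We write $M_H(X,v)$ for the moduli space of $H$-semistable sheaves on $X$ with Mukai vector $v$.

\begin{theorem}\label{thm:lifting}
Let $X$ be a K3 surface over an algebraically closed field $k$ of characteristic $p>0$. Let $v$ be a Mukai vector of positive rank and of type $(m,d)$, and let $H$ be a $v$-generic polarization.
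\begin{enumerate}
\item $M_H(X,v)$ is a normal projective variety of dimension $v^2+2$.
\item If $p^s$ divides $m$, then $M_H(X,v)$ has a lift whose geometric generic fiber is $M_{H'}(X',v')$, where $X'$ is a K3 surface, $v'$ has type $(m/p^s,p^{2s}d)$, and $H'$ is $v'$-generic.
\end{enumerate}
In particular, if $m$ is a power of $p$, then $M_H(X,v)$ lifts to a hyperk\"ahler manifold of type $\KK^{[m^2d+1]}$.
\end{theorem}

Theorem \ref{thm:abelian} is the analogue for abelian surfaces. For comparison, suppose that $m\geq2$ and $(m,d)\neq(2,1)$. Kaledin--Lehn--Sorger \cite{KLS06} showed that the complex moduli spaces of type $(m,d)$ are locally factorial and have no symplectic resolution. Their singularities are terminal, so by \cite{Nam06} all of their deformations are locally trivial. These singularities therefore cannot be removed in characteristic 0. By Theorem \ref{thm:lifting}, they can be removed by reducing and lifting again, once for each prime dividing $m$ (Corollary \ref{cor:chain}).

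We describe the proof. Deligne \cite{Del81} showed that a polarized K3 surface lifts to characteristic 0, and Bragg \cite{Bra} showed that one may also lift a class in $\HH^2(X,\mu_n)$. He found that when $p$ divides $n$ the resulting moduli space has a nonreduced component in characteristic $p$, so that even the zero class has nontrivial deformations. Our lifts come from deformations of this kind. Given an ample line bundle $L$, we choose a lift of $X$ to which $L^p$ extends but $L$ does not. If $c_1(w)=c_1(L)$, then $pw$ is a primitive Mukai vector on the generic fiber, and there every semistable sheaf with this Mukai vector is stable.

Most of the work is to identify the special fiber of the relative moduli space. Geometric invariant theory does not in general commute with reduction modulo $p$, so different lifts of $X$ could a priori produce different schemes, each merely homeomorphic to $M_H(X,v)$. The usual remedy is to discard finitely many primes (see \cite[Appendix B]{CBVdB04}). This is not available to us, because $p$ divides the rank, and $\GL_p$ occurs among the automorphism groups of the sheaves. We prove instead that the structure sheaf of the moduli stack has no higher cohomology over the moduli space. This reduces to a vanishing theorem for the zero fiber of a quiver moment map, which holds in every characteristic.

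Several of the ingredients have precedents. It is well known that a primitive line bundle can specialize to a $p$th power \cite[\S3]{BO83}, and our lifts of $X$ are analogous to the quasi-canonical lifts of Gross \cite{Gro86}. The local study of the complex moduli spaces by moment maps is due to O'Grady \cite{OG99} and Kaledin--Lehn--Sorger \cite{KLS06}. Fu--Li--Zou \cite{FLZ} studied O'Grady's sixfolds in odd characteristic. Finally, de Cataldo--Rapagnetta--Sacc\`a \cite{dCRS21} and Perego--Rapagnetta \cite{PR23} compared the cohomology of singular and smooth complex moduli spaces, using Lagrangian fibrations with the same smooth fibers.

Our method does not produce a new deformation type. We also do not know whether the pairs of types in Theorem \ref{thm:main} meet in any odd characteristic.

\vspace{.4cm}
\noindent\textbf{Summary:} In \S\ref{sec:line bundles} we construct the lifts of the surface. In \S\ref{sec:moment} we prove normality and vanishing for the zero fiber of the moment map. This section does not involve surfaces. In \S\ref{sec:moduli} we show that the moduli spaces commute with reduction modulo $p$, and deduce Theorem \ref{thm:lifting}. In \S\ref{sec:abelian} we treat the Albanese fibers attached to an abelian surface. Theorem \ref{thm:main} and Corollary \ref{cor:two classes} are proved in \S\ref{sec:application}.

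\vspace{.4cm}
\noindent\textbf{Conventions:} The field $k$ is algebraically closed of characteristic $p>0$, and $W=W(k)$. The letter $R$ denotes a DVR which is a finite extension of $W$, with uniformizer $\varpi$ and geometric generic point $\overline{\eta}$. A \emph{lift} of a projective $k$-scheme is a flat projective scheme over some such $R$, together with an identification of its special fiber with the given scheme. Lifts of abelian surfaces are taken to be abelian schemes. We apply results on complex moduli spaces over $\overline{\eta}$ by the Lefschetz principle. When $k=\Fbar_p$ we fix an isomorphism between the algebraic closure of $W[1/p]$ and $\CC$. Stability means Gieseker stability, and cohomology of an algebraic group means rational cohomology.

\section{Deformations of powers of a line bundle}\label{sec:line bundles}

Let $X$ be a K3 surface or an abelian surface over $k$, with universal formal deformation $\mf X\to\Spf\Lambda$. The ring $\Lambda$ is a power series ring over $W$ in 20 or 4 variables. If $N$ is an ample line bundle on $X$, then the locus in $\Spf\Lambda$ over which $N$ extends is a closed formal subscheme defined by a single equation $f_N$, and $f_N$ is not divisible by $p$. For K3 surfaces this is \cite[1.5, 1.6]{Del81}. For abelian surfaces the first assertion is in \cite[\S2.3]{Oor71}. The second holds because every moduli space of polarized abelian surfaces over $k$ has dimension 3 \cite{NO80}.

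\begin{lemma}\label{lem:factor}
We have $f_{N^p}=f_Ng$ for an element $g\in\Lambda$ which generates the same ideal of $\Lambda/(f_N)$ as $p$.
\end{lemma}
\begin{proof}
Write $f=f_N$ and $B=\Lambda/(f)$, and choose an extension $\ms N$ of $N$ to $\mf X_B$. As $\ms N^p$ extends $N^p$, we have $f_{N^p}=fg$ for some $g$. The $B$-modules $(f)/(f^2)$ and $\HH^2(\mf X_B,\ms O)$ are free of rank one. We may therefore view the obstruction to extending $\ms N$ over $\Lambda/(f^2)$ as an element $o\in B$. The obstruction for $\ms N^p$ is $po$. Any other extension of $N$ or of $N^p$ over $B$ differs from the given one by a point of the formal Picard group, which is formally smooth, and so has the same obstruction.

Let $\mf a\subset\Lambda$ be an ideal containing $f$. By functoriality of obstructions, $N$ extends over $\Lambda/f\mf a$ if and only if $o\in\mf aB$. By the definition of $f$, this happens if and only if $f\in f\mf a$, that is, $\mf a=\Lambda$. Hence $o$ is a unit. Applying the same reasoning to $N^p$, we see that $po\in\mf aB$ if and only if $g\in\mf a$. This gives the result.
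\end{proof}

If $\wX$ is a lift of $X$, we regard $\NS(\wX_{\overline\eta})$ as a sublattice of $\NS(X)$ by specialization.

\begin{proposition}\label{prop:surface lift}
Let $L$ be an ample line bundle on $X$ and let $s\geq0$. There is a lift $\wX$ of $X$ such that $L^{p^s}$ extends to $\wX$ and
\[
\NS(\wX_{\overline\eta})\cap\ZZ\,c_1(L)=\ZZ\,p^sc_1(L).
\]
\end{proposition}
\begin{proof}
If $s=0$, put $g=f_L$. If $s\geq1$, put $N=L^{p^{s-1}}$ and let $g$ be as in Lemma \ref{lem:factor}. In both cases $g$ is a nonunit which divides $f_{L^{p^s}}$, and so is not divisible by $p$. Complete $p,g$ to a system of parameters $p,g,h_1,\dots,h_e$ of $\Lambda$. The ring $\Lambda/(g,h_1,\dots,h_e)$ is finite and flat over $W$, so there is a local $W$-homomorphism $\Lambda\to R$ which kills $g$. The ample line bundle $L^{p^s}$ extends to the resulting formal scheme, which therefore algebraizes to a lift $\wX$.

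It remains to show that $c_1(N)\notin\NS(\wX_{\overline\eta})$ when $s\geq1$. Otherwise, after a finite extension of $R$, some line bundle algebraically equivalent to $N$ would extend to $\wX$. As $\Pic^0_{\wX/R}$ is smooth, $N$ itself would extend, and $f_N$ would vanish in $R$. This is impossible, because $p\in(f_N,g)$ by Lemma \ref{lem:factor}.
\end{proof}

\begin{remark}
Suppose that $X$ is a K3 surface and $s=1$, and let $\wL$ be the extension of $L^p$. The class of $\wL$ in $\HH^2(\wX,\mu_p)$ vanishes on $X$ but not on $\wX_{\overline\eta}$. We thus obtain a nontrivial lift of the pair $(X,0)$ in the sense of \cite[\S5]{Bra}. If $X$ is ordinary, then in Serre--Tate coordinates Lemma \ref{lem:factor} is the factorization $q^p-1=(q-1)(1+q+\dots+q^{p-1})$, and our lift has $q$ equal to a primitive $p$th root of unity.
\end{remark}

\section{The zero fiber of the moment map}\label{sec:moment}

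Let $V_1,\dots,V_l$ be nonzero finite dimensional $k$-vector spaces, and put $V=\bigoplus V_i$ and $n=\dim V$. Fix integers $b_{ij}\geq1+\delta_{ij}$ for $1\leq i,j\leq l$. We set
\[
G=\prod_i\GL(V_i),\qquad T=\bigoplus_{i,j}\Hom(V_i,V_j)^{\oplus b_{ij}},\qquad U=T\oplus T^\vee.
\]
Let $\mf g$ be the Lie algebra of $G$ and let $\mf q=\mf g/k$ be its quotient by the scalar endomorphisms of $V$. The scalars act trivially on $T$, so we may define the moment map
\[
\mu:U\to\mf q^\vee,\qquad\mu(x,y)(\xi)=\langle\xi\cdot x,y\rangle.
\]
Let $Z\subset U$ be the scheme theoretic fiber $\mu^{-1}(0)$.

\subsection{Normality}
The following dimension count is a variant of that of Crawley-Boevey \cite{CB01} (see also \cite[\S3]{KLS06}). We give it in full, because we need it in small characteristic.

\begin{proposition}\label{prop:normal}
The scheme $Z$ is integral and normal, and has codimension $\dim\mf q$ in $U$.
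\end{proposition}
\begin{proof}
If $n=1$ then $Z=U$, so we assume that $n\geq2$. Put $\delta=\dim U-\dim\mf q$. Every component of $Z$ has dimension at least $\delta$. The map $\mu$ is smooth at $(x,y)$ if and only if no nonscalar element of $\mf g$ kills both $x$ and $y$.

Consider the variety $I$ of pairs $(\xi,x)\in\mf g\times T$ such that $\xi$ is not scalar and $\xi\cdot x=0$. We partition the nonscalar elements $\xi$ into finitely many strata, according to the number $e$ of eigenvalues of $\xi$ on $V$ and the Jordan type of each eigenvalue on each $V_i$. Let $c_{ij}$ be the codimension in $\Hom(V_i,V_j)$ of the space of maps which commute with $\xi$. These numbers are constant on each stratum, and the stratum has dimension $e+\sum_ic_{ii}$. The part of $I$ lying over it has dimension
\[
e+\sum_ic_{ii}+\dim T-\sum_{i,j}b_{ij}c_{ij}\leq\dim T+e-\sum_{i,j}c_{ij}.
\]
The last sum is the codimension of the centralizer of $\xi$ in $\End(V)$, which is at least $2n-2$. As $e\leq n$, we obtain $\dim I\leq\dim T+2-n$.

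Let $T_t\subset T$ be the locus of points whose annihilator in $\mf g$ has dimension $t$, and let $Z_t\subset Z$ be its preimage. The map $\mu$ is smooth along $Z_1$. If $t\geq2$, then $\dim T_t+t\leq\dim I$. The fiber of $Z$ over $x\in T_t$ is the orthogonal of $\mf g\cdot x$, which has dimension $\dim T-\dim\mf g+t$. Therefore
\[
\dim Z_t\leq2\dim T-\dim\mf g+2-n=\delta+1-n\qquad(t\geq2).
\]
It follows that $Z$ is a complete intersection of dimension $\delta$, and that it is regular in codimension one if $n\geq3$.

Suppose that $n=2$. If $G=\mathbf G_m^2$, then $Z$ is a hypersurface. Its singular points lie in the subspace where all maps between $V_1$ and $V_2$ vanish, which has codimension at least 4 in $U$. If $G=\GL_2$, then $U=\End(V)^{\oplus2b}$ with $b\geq2$, and $\delta=8b-3$. At a singular point, all $2b$ matrices lie in $k[\xi]$ for some $[\xi]\in\PP(\mf q)=\PP^2$. Such points form a set of dimension at most $4b+2\leq\delta-3$.

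In all cases $Z$ is normal by Serre's criterion. Being a cone, it is connected, and hence integral.
\end{proof}

\subsection{Vanishing of cohomology}
We use three facts about $G$-modules with a good filtration. They have no higher cohomology \cite[II.4.13]{Jan03}. They are closed under tensor products \cite[II.4.21]{Jan03}. Finally, the symmetric powers of $\Hom(V_i,V_j)$ are filtered by tensor products of Schur modules \cite[III.1.4]{ABW82}, and so have good filtrations. Both $U^\vee$ and $\mf g$ are direct sums of modules of the form $\Hom(V_i,V_j)$. It follows that $k[U]$ and all of the $\Sym^a\mf g$ have good filtrations. Exterior powers of $\mf g$ need not have them, but the following argument shows that the failure is small enough.

\begin{proposition}\label{prop:vanishing}
We have $\HH^i(G,k[Z])=0$ for all $i>0$.
\end{proposition}
\begin{proof}
Let us say that a $G$-module $F$ satisfies $(\ast_j)$ if $\HH^i(G,F\otimes F')=0$ for every $i>j$ and every $F'$ with a good filtration. This property is preserved by tensoring $F$ with a module which has a good filtration.

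We first show by induction that $\bigwedge^j\mf g$ satisfies $(\ast_j)$. This is clear for $j=0$. For $j\geq1$ we have the exact Koszul complex
\[
0\to\textstyle\bigwedge^j\mf g\to\bigwedge^{j-1}\mf g\otimes\Sym^1\mf g\to\bigwedge^{j-2}\mf g\otimes\Sym^2\mf g\to\dots\to\Sym^j\mf g\to0.
\]
In this right resolution of $\bigwedge^j\mf g$, the term $\bigwedge^{j-a}\mf g\otimes\Sym^a\mf g$ lies in degree $a-1$ and satisfies $(\ast_{j-a})$. Hence $\bigwedge^j\mf g$ satisfies $(\ast_{j-1})$, and in particular $(\ast_j)$. A second induction, using the exact sequences
\[
0\to\textstyle\bigwedge^{j-1}\mf q\to\bigwedge^j\mf g\to\bigwedge^j\mf q\to0,
\]
shows that $\bigwedge^j\mf q$ satisfies $(\ast_j)$.

By Proposition \ref{prop:normal}, the components of $\mu$ form a regular sequence. Thus $k[Z]$ has a finite left resolution with $j$th term $\bigwedge^j\mf q\otimes k[U]$. The group $\HH^i(G,k[Z])$ is therefore filtered by subquotients of the groups $\HH^{i+j}(G,\bigwedge^j\mf q\otimes k[U])$, all of which vanish if $i>0$.
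\end{proof}

\section{Moduli of semistable sheaves in mixed characteristic}\label{sec:moduli}

\subsection{Mukai vectors and generic polarizations}\label{ssec:generic}
Let $X$ be a K3 or abelian surface over an algebraically closed field. Mukai vectors lie in the lattice $\ZZ\oplus\NS(X)\oplus\ZZ$, where $(r,c,a)^2=c^2-2ra$. Suppose that $v=(r,c,a)$ with $r>0$. We call an ample line bundle $H$ \emph{$v$-generic} if $H\cdot D\neq0$ for every $D\in\NS(X)$ with
\begin{equation}\label{eq:walls}
-\tfrac{r^2}{4}(v^2+2r^2)\leq D^2<0.
\end{equation}
The hyperplanes $D^\perp$ are locally finite in the ample cone, and divide it into chambers.

The usual theory \cite[\S4.C]{HL10} applies in every characteristic. Indeed, let $E$ be slope semistable with Mukai vector $v$, and let $v_i=(r_i,c_i,a_i)$ be the Mukai vectors of its slope stable factors. These factors are simple, so Serre duality gives $v_i^2\geq-2$. The classes $D_{ij}=r_jc_i-r_ic_j$ are orthogonal to $H$, and
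\[
\frac{v^2}{r}=\sum_i\frac{v_i^2}{r_i}-\sum_{i<j}\frac{D_{ij}^2}{rr_ir_j}.
\]
By the Hodge index theorem, each $D_{ij}$ is either zero or satisfies \eqref{eq:walls}. It follows as in loc.\ cit.\ that stability and semistability are constant on a chamber. Moreover, if $H$ is $v$-generic, then the stable factors of a semistable sheaf with Mukai vector $v$ have Mukai vectors proportional to $v$.

If $X$ is abelian, we write $K_H(X,v)$ for a fiber of the Albanese map of $M_H(X,v)$, which we recall in \S\ref{sec:abelian}. We will use the following results over $\CC$. They are collected in \cite[\S1]{PR23}.

\begin{theorem}\label{thm:complex}
Let $X$ be a complex projective K3 or abelian surface, let $v$ have positive rank and type $(m,d)$, and let $H$ be $v$-generic. Put $Y=M_H(X,v)$ in the K3 case and $Y=K_H(X,v)$ in the abelian case.
\begin{enumerate}
\item $M_H(X,v)$ is normal and irreducible of dimension $v^2+2$. In the abelian case, $Y$ is normal and irreducible of dimension $v^2-2$ \cite{KLS06,PR23}.
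\item If $m=1$, then $Y$ is a hyperk\"ahler manifold of type $\KK^{[d+1]}$ in the K3 case, and of type $\Kum_{d-1}$ in the abelian case with $d\geq3$ \cite{Yos01}.
\item If $(m,d)=(2,1)$, then $Y$ has a projective resolution which is a hyperk\"ahler manifold, of type $\OG10$ in the K3 case and $\OG6$ in the abelian case \cite{OG99,OG03,LS06,PR13}.
\item In each case, $Y$ depends only on $(m,d)$ up to locally trivial deformation \cite[Theorem 1.7]{PR23}.
\end{enumerate}
\end{theorem}

Until the proof of Theorem \ref{thm:lifting}, we work in the following situation.

\begin{situation}\label{sit}
Let $X$ be a K3 or abelian surface over $k$. Let $v=mw$, where $w$ is primitive of positive rank and $w^2=2d>0$. Let $L$ be a $v$-generic ample line bundle with $c_1(L)=c_1(w)$. Let $\wX$ be a lift of $X$ over $R$, equipped with an extension $\wL$ of $L^m$.
\end{situation}

Then $v$ is also a Mukai vector on $\wX_{\overline\eta}$, and $\wL$ is $v$-generic there, because $\NS(\wX_{\overline\eta})$ is a sublattice of $\NS(X)$. Let $P\subset\Pic_{\wX/R}$ be the translate of $\Pic^0_{\wX/R}$ by $\wL$. It is an open and closed subscheme, and is smooth over $R$. Let $\ms M$ be the stack over $R$ of families of $\wL$-semistable sheaves with Mukai vector $v$. The determinant of such a family lies in $P$.

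We recall the construction of the moduli space from \cite[\S4]{Lan04}, which rests on \cite{Ses77}. We have $\ms M=[Q/\Gamma]$, where $Q$ is an open subscheme of a Quot scheme and $\Gamma$ is a general linear group. There is a projective $R$-scheme $\wM$ and an affine morphism $Q\to\wM$ which is locally of the form $\Spec A\to\Spec A^\Gamma$. This morphism is surjective, and sends closed invariant subsets to closed subsets. The closed orbits in a geometric fiber of $Q$ correspond to polystable sheaves. The formation of $\wM$ commutes with flat base change, so that $\wM_{\overline\eta}=M_{\wL}(\wX_{\overline\eta},v)$. The space $M:=M_L(X,v)$ is obtained by taking invariants after reducing modulo $\varpi$, and the natural map
\begin{equation}\label{eq:comparison}
M\to\wM\otimes_Rk
\end{equation}
is finite and bijective. The stack of stable sheaves is a $\mathbf G_m$-gerbe over an open subscheme of $\wM$. Over this subscheme, taking invariants commutes with arbitrary base change.

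\subsection{Deformations of a polystable sheaf}
Let $E=\bigoplus_iE_i\otimes V_i$ be a polystable sheaf on $X$ with Mukai vector $v$, where the $E_i$ are stable and pairwise nonisomorphic. Write $v(E_i)=m_iw$. We have $\Aut(E)=G=\prod\GL(V_i)$, and Riemann--Roch gives
\[
\dim\Ext^1(E_i,E_j)=2b_{ij},\qquad\text{where }b_{ij}=m_im_jd+\delta_{ij}.
\]
Thus the results of \S\ref{sec:moment} apply to the data $(V_i,b_{ij})$, and we keep the notation of that section. Let $S$ be the miniversal deformation ring of $E$ over $R$, and put $S_k=S/\varpi S$.

\begin{proposition}\label{prop:local}
There is a $G$-equivariant isomorphism $\Ext^1(E,E)\cong U$ which identifies the tangent cone of $S_k$ with $Z$. The ring $S_k$ is normal, and $S$ is flat over $R$.
\end{proposition}
\begin{proof}
By the theorem of Lieblich--Olsson \cite{LO22}, the trace of the obstruction to deforming a sheaf is the obstruction to deforming its determinant. As $P$ is smooth over $R$, all obstructions for $E$ lie in the kernel of
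\[
\tr:\Ext^2(E,E)\to\HH^2(X,\ms O_X)\cong k.
\]
This map is Serre dual to the inclusion $k\subset\mf g=\End(E)$, so its kernel is $\mf q^\vee$. Therefore $S=R[[z_1,\dots,z_e]]/J$, where $e=\dim\Ext^1(E,E)$ and $J$ is generated by at most $\dim\mf q$ elements.

The obstruction to extending a class $u\in\Ext^1(E,E)$ over $k[t]/(t^3)$ is, up to sign, the Yoneda square $u\circ u$. This has two consequences. First, $\tr(u\circ u)=0$, so Mukai's perfect pairing $\omega(u,u')=\tr(u\circ u')$ is alternating, even if $p=2$. Second, the quadratic forms
\[
q_\xi(u)=\tr(\xi\circ u\circ u),\qquad\xi\in\mf g,
\]
vanish on the tangent cone of $S_k$. Indeed, they are the components of the obstruction to extending the universal first order deformation over $k[[z_1,\dots,z_e]]/(z_1,\dots,z_e)^3$, and this deformation does extend over $S_k$.

The pairing $\omega$ is alternating on each $\Ext^1(E_i,E_i)$, and puts $\Ext^1(E_i,E_j)$ in duality with $\Ext^1(E_j,E_i)$. We may therefore choose decompositions $\Ext^1(E_i,E_j)=B_{ij}\oplus B'_{ij}$ into subspaces of dimension $b_{ij}$, such that $\bigoplus B_{ij}$ and $\bigoplus B'_{ij}$ are isotropic. We identify $T$ with $\bigoplus\Hom(V_i,V_j)\otimes B_{ij}$, and use $\omega$ to identify $T^\vee$ with $\bigoplus\Hom(V_i,V_j)\otimes B'_{ij}$. This gives the isomorphism $\Ext^1(E,E)\cong U$.

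The group $\Ext^2(E_i,E_j)$ vanishes if $i\neq j$, and is identified with $k$ by the trace if $i=j$. By isotropy, we thus have $x\circ x=0$ and $y\circ y=0$ for $x\in T$ and $y\in T^\vee$. Hence
\[
q_\xi(x+y)=\tr(\xi xy)+\tr(\xi yx)=\tr\big((\xi x-x\xi)y\big)=\mu(x,y)(\xi).
\]
It follows that the associated graded ring $\gr S_k$ is a quotient of $k[Z]$. By Proposition \ref{prop:normal}, $k[Z]$ is a normal domain of dimension $e-\dim\mf q$. As $\dim S_k\geq e-\dim\mf q$, we conclude that $\gr S_k=k[Z]$. A noetherian local ring whose associated graded ring is a normal domain is normal, so $S_k$ is normal. Finally, since $\dim S_k=e-\dim\mf q$, the generators of $J$ together with $\varpi$ form a regular sequence. Thus $\varpi$ is not a zero divisor in $S$.
\end{proof}

\begin{corollary}\label{cor:normal}
The scheme $\wM$ is normal, integral, and flat over $R$. The scheme $M$ is normal and integral of dimension $v^2+2$. Its stable locus is smooth, with complement of codimension at least two.
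\end{corollary}
\begin{proof}
Every nonempty closed invariant subset of $Q_k$ contains a closed orbit. By Proposition \ref{prop:local}, it follows that $Q_k$ is normal and that $Q$ is flat over $R$. In particular, $Q$ is normal along $Q_k$. The image in $\wM$ of the nonnormal locus of $Q$ is closed and misses the special fiber, and so is empty. Passing to invariants, we find that $M$ and $\wM$ are normal and that $\wM$ is flat.

By Theorem \ref{thm:complex}, the geometric generic fiber of $\wM$ is irreducible of dimension $v^2+2$. Hence $\wM$ is integral, and its special fiber is connected of dimension $v^2+2$. As \eqref{eq:comparison} is a homeomorphism, $M$ is integral of this dimension.

Proposition \ref{prop:local} applies also to each vector $jw$ with $1\leq j\leq m$, on a lift to which $L$ extends. It shows that the stable sheaves on $X$ with Mukai vector $jw$ form a smooth space of dimension $2j^2d+2$. The polystable sheaves with $l\geq2$ stable summands, of Mukai vectors $j_1w,\dots,j_lw$, therefore form a subset of $M$ of dimension at most
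\[
\sum_a(2j_a^2d+2)\leq2m^2d-2l(l-1)d+2l\leq v^2.\qedhere
\]
\end{proof}

\subsection{Reduction modulo $p$}
We now pass from the tangent cone to the stack. We use the theorem of Touz\'e and van der Kallen \cite{TvdK10}: if a reductive group over $k$ acts on a finitely generated $k$-algebra, then the cohomology algebra is finitely generated. In particular, each cohomology group is a finite module over the invariants. The argument is that of the theorem on formal functions (compare \cite{AHL}).

\begin{proposition}\label{prop:acyclic}
Let $\Spec A\subset Q$ be the preimage of an affine open subscheme of $\wM$, and put $A_k=A/\varpi A$. We have $\HH^i(\Gamma,A_k)=0$ for all $i>0$.
\end{proposition}
\begin{proof}
Fix $i>0$, and let $\mf m$ be a maximal ideal of $A_k^\Gamma$. Let $I\subset A_k$ be the ideal of the closed orbit lying over $\mf m$, so that $\mf m=I^\Gamma$. Let $E$ be the corresponding polystable sheaf. The stabilizer $G=\Aut(E)$ is smooth, so $I$ defines the closed substack $\mathrm BG\subset\ms M_k$.

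The map $\Spec S_k\to\ms M_k$ is flat. By miniversality, the preimage of $\mathrm BG$ has zero tangent space, and so is the reduced closed point. Hence the sheaf of graded algebras on $\mathrm BG$ defined by $\bigoplus_aI^a/I^{a+1}$ has fiber $\gr S_k$. This algebra is generated by its part of degree one, which is the $G$-module $\Ext^1(E,E)^\vee$. By Proposition \ref{prop:local} it is therefore $G$-equivariantly isomorphic to $k[Z]$, and Proposition \ref{prop:vanishing} gives
\[
\bigoplus_a\HH^i(\Gamma,I^a/I^{a+1})=\HH^i(G,k[Z])=0.
\]
It follows that $\HH^i(\Gamma,I^a)\to\HH^i(\Gamma,A_k)$ is surjective for every $a$.

We apply finite generation to the Rees algebra $\bigoplus_aI^a$. The graded module $\bigoplus_a\HH^i(\Gamma,I^a)$ over $\bigoplus_a(I^a)^\Gamma$ is generated in degrees less than some $a_0$. As $(I^a)^\Gamma\subset\mf m$ for $a>0$, the image of $\HH^i(\Gamma,I^{a_0})$ in $\HH^i(\Gamma,A_k)$ is contained in $\mf m\HH^i(\Gamma,A_k)$. We conclude that $\HH^i(\Gamma,A_k)=\mf m\HH^i(\Gamma,A_k)$. This module is finite over $A_k^\Gamma$ and $\mf m$ was arbitrary, so it vanishes by Nakayama's lemma.
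\end{proof}

\begin{theorem}\label{thm:base change}
In Situation \ref{sit}, the map $M\to\wM\otimes_Rk$ is an isomorphism. Thus $\wM$ is a lift of $M_L(X,v)$.
\end{theorem}
\begin{proof}
For $a\geq1$, let $\ms B_a$ be the quasicoherent sheaf of algebras on $\wM$ given locally by $(A/\varpi^aA)^\Gamma$. The relative spectrum of $\ms B_1$ is $M$, so $\ms B_1$ is coherent. As $A$ is flat over $R$, Proposition \ref{prop:acyclic} and induction give $\HH^1(\Gamma,A/\varpi^aA)=0$. We therefore have exact sequences
\[
0\to\ms B_a\xrightarrow{\varpi^b}\ms B_{a+b}\to\ms B_b\to0.
\]
These show that $\ms B_a$ is coherent and flat over $R/\varpi^a$, and that $\ms B_{a+1}/\varpi^a\ms B_{a+1}=\ms B_a$. By Grothendieck's existence theorem, the $\ms B_a$ come from a finite morphism $M'\to\wM$, where $M'$ is flat over $R$ with special fiber $M$. As $M$ is normal and connected, so is $M'$.

By Corollary \ref{cor:normal}, $M$ contains a stable point. Near this point we have $\ms B_a=\ms O_{\wM}/\varpi^a$ for all $a$, so $M'\to\wM$ is an isomorphism over a neighborhood of it. Thus $M'\to\wM$ is a finite birational morphism of integral schemes. As $\wM$ is normal, it is an isomorphism.
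\end{proof}

We will also need to compare polarizations on different lifts.

\begin{lemma}\label{lem:polarization}
Given finitely many lifts $(\wX,\wL)$ as in Situation \ref{sit}, there is an ample line bundle $\Theta$ on $M$ which extends to each of the corresponding lifts $\wM$.
\end{lemma}
\begin{proof}
Let $\ms E$ be the universal sheaf on $\ms M\times_R\wX$, let $\pi$ be the projection to $\ms M$, and let $h$ be the Hilbert polynomial of $v$ with respect to $\wL$. By the construction of $\wM$, for $b\gg a\gg0$ a positive power of
\[
\det\pi_*(\ms E\otimes\wL^b)^{\otimes h(a)}\otimes\det\pi_*(\ms E\otimes\wL^a)^{\otimes-h(b)}
\]
descends to an ample line bundle on $\wM$. We choose the same $a$, $b$, and power for all of the given lifts. The resulting line bundles on $M$ have isomorphic pullbacks to $\ms M_k$. The direct image of $\ms O_{\ms M_k}$ is $\ms O_M$, so they are isomorphic by the projection formula.
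\end{proof}

\begin{lemma}\label{lem:type}
Let $X$, $v$, and $L$ be as in Situation \ref{sit}, and suppose that $p^s$ divides $m$. If $\wX$ is the lift of Proposition \ref{prop:surface lift}, then $L^m$ extends to $\wX$, and $v$ has type $(m/p^s,p^{2s}d)$ on $\wX_{\overline\eta}$.
\end{lemma}
\begin{proof}
The Mukai vectors on $X$ proportional to $w$ are the integer multiples $jw$. Such a vector comes from $\wX_{\overline\eta}$ if and only if $jc_1(L)\in\NS(\wX_{\overline\eta})$, that is, if and only if $p^s$ divides $j$. Hence $p^sw$ is primitive on $\wX_{\overline\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Write $v=mw$. Tensoring with $H^t$ changes neither the moduli space nor the bound \eqref{eq:walls}, and replaces $c_1(w)$ by $c_1(w)+t\operatorname{rk}(w)c_1(H)$. For large $t$ this class is ample and lies in the chamber of $H$. We may therefore assume that $H$ is a line bundle $L$ with $c_1(L)=c_1(w)$. We take the lift $\wX$ of Lemma \ref{lem:type}. Part (1) is then Corollary \ref{cor:normal}, and part (2) follows from Theorem \ref{thm:base change}. The last assertion follows from Theorem \ref{thm:complex}(2).
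\end{proof}

\section{Albanese fibers for abelian surfaces}\label{sec:abelian}

We remain in Situation \ref{sit}, and assume that $X$ is abelian. Let $\Phi$ be the Fourier--Mukai transform from $\wX$ to the dual abelian scheme $\wX^\vee$. The assignment $E\mapsto(\det E,\det\Phi(E))$ defines a morphism
\[
\wM\to\Pic_{\wX/R}\times_R\Pic_{\wX^\vee/R}.
\]
We enlarge $R$ so that $\wM$ has a section. As $\wM$ is connected, this morphism then lands in a translate of $\wX^\vee\times_R\wX$. We fix a $k$-point of this translate, independently of the lift, and choose an $R$-point through it as origin. We obtain the \emph{Albanese map}
\[
\mf a:\wM\to\wX^\vee\times_R\wX.
\]
Let $\widetilde K$ be its scheme theoretic fiber over the origin. By Theorem \ref{thm:base change}, the special fiber $K=K_L(X,v)$ of $\widetilde K$ does not depend on the lift.

The abelian scheme $\ms G=\wX\times_R\wX^\vee$ acts on $\wM$, by translation and by tensoring with line bundles. By the rigidity lemma \cite[Proposition 6.1]{MFK94}, there is a homomorphism $\varphi:\ms G\to\wX^\vee\times_R\wX$ such that $\mf a(g\cdot E)=\varphi(g)+\mf a(E)$. Because $v^2\neq0$, it is an isogeny on the generic fiber (\cite[\S4]{Yos01}, \cite[\S2.2]{PR23}), and hence is finite and flat over $R$. The action gives an isomorphism
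\begin{equation}\label{eq:isotrivial}
\ms G\times_R\widetilde K\cong\ms G\times_{\varphi,\mf a}\wM.
\end{equation}
In the cases we need, $\varphi$ is inseparable on the special fiber. The normality of $K$ therefore does not follow formally from that of $M$, and we have to control the critical locus of $\mf a$.

\begin{lemma}\label{lem:critical}
Let $E$ be a stable sheaf on $X$ with Mukai vector $v$. The map $\mf a_k$ is smooth at $E$ if and only if the infinitesimal action $\Lie\ms G_k\to\Ext^1(E,E)$ is injective.
\end{lemma}
\begin{proof}
By \cite{LO22}, the differential of $\mf a_k$ sends $u\in\Ext^1(E,E)$ to
\[
(\tr u,\tr\Phi(u))\in\HH^1(X,\ms O)\oplus\HH^1(X^\vee,\ms O).
\]
An element $\beta\in\Lie X^\vee=\HH^1(X,\ms O)$ acts as $\beta\cdot\mathrm{id}_E$, and $\omega(u,\beta\cdot\mathrm{id}_E)=\tr(u)\cup\beta$. The functor $\Phi$ turns translations into tensor products with line bundles \cite{Muk81}. It preserves $\omega$ up to a nonzero scalar, because it respects composition and $\Ext^2(E,E)$ is one dimensional. The same formula on $X^\vee$ thus computes the pairing of $u$ with the image of $\Lie X=\HH^1(X^\vee,\ms O)$. The cup product on $\HH^1(\ms O)$ of an abelian surface is perfect. Hence, up to a nonzero scalar on each summand, the differential of $\mf a_k$ is the transpose of the infinitesimal action.
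\end{proof}

\begin{lemma}\label{lem:example}
If $w$ has rank one, then $\mf a_k$ is smooth at some stable point of $M$.
\end{lemma}
\begin{proof}
Choose pairwise nonisomorphic line bundles $L_1,\dots,L_m$ algebraically equivalent to $L$, and a reduced subscheme $D\subset X$ consisting of $md$ points. Choose surjections $L_i\to\ms O_D$, and let $E$ be the kernel of their sum $\bigoplus L_i\to\ms O_D$. We have $v(E)=v$. Let $F\subset E$ be a saturated subsheaf of rank $0<j<m$ with the same slope as $E$. The saturation of $F$ in $\bigoplus L_i$ is a sum of $j$ of the $L_i$, and $F$ has colength $md$ in it. Thus
\[
\chi(F)/j=\chi(L)-md/j<\chi(L)-d=\chi(E)/m,
\]
and $E$ is stable.

Suppose that $(\partial,\beta)\in\Lie X\oplus\Lie X^\vee$ induces the trivial deformation of $E$. The $m$th Fitting ideal of $E$ is the ideal of $D$, and Fitting ideals commute with base change. Therefore $\partial$ is tangent to $D$, and so $\partial=0$. It follows that $\beta\cdot\mathrm{id}_E$ vanishes in $\HH^1(X,\ms End(E))\subset\Ext^1(E,E)$. The inclusion $\ms O_X\to\ms End(E)$ is split by the first diagonal entry of $\ms End(E)\subset\ms End(\bigoplus L_i)$, so $\beta=0$. We conclude by Lemma \ref{lem:critical}.
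\end{proof}

\begin{theorem}\label{thm:abelian}
In Situation \ref{sit}, suppose that $X$ is an ordinary abelian surface and that $w$ has rank one. Then $K_L(X,v)$ is a normal projective variety of dimension $v^2-2$, and $\widetilde K$ is a lift of it. In particular, if $p^s$ divides $m$, then $K_L(X,v)$ has a lift whose geometric generic fiber is $K_{H'}(X',v')$, where $v'$ has type $(m/p^s,p^{2s}d)$ and $H'$ is $v'$-generic.
\end{theorem}
\begin{proof}
By \eqref{eq:isotrivial}, $\ms G\times_R\widetilde K$ is finite and flat over $\wM$. Hence $\widetilde K$ is flat over $R$, and by Theorem \ref{thm:complex}(1) its special fiber $K$ is connected of dimension $v^2-2$. As $M$ satisfies Serre's condition $S_2$, so does $\ms G_k\times K$, and therefore so does $K$.

Let $C\subset M$ be the closed subset of points which are not stable or at which $\mf a_k$ is not smooth. It is invariant under $\ms G_k$, so by \eqref{eq:isotrivial} the codimension of $C\cap K$ in $K$ equals that of $C$ in $M$. To prove that $K$ is normal, it suffices to show that this codimension is at least two. By Corollary \ref{cor:normal}, we need only consider the stable locus $M^s$.

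Let $E\in C\cap M^s$. By Lemma \ref{lem:critical}, its stabilizer meets the kernel of Frobenius on $\ms G_k$ nontrivially. As $X$ is ordinary, this kernel is $\mu_p^4$. Thus $E$ is fixed by one of the finitely many subgroups $\mu_p\subset\ms G_k$. The action of this subgroup on $\Ext^1(E,E)$ preserves $\omega$, because $\ms G_k$ respects composition and traces and acts trivially on $\HH^2(X,\ms O_X)$. The subspace of weight zero is therefore nondegenerate for the alternating form $\omega$, and so has even codimension. This subspace is the tangent space to the fixed locus of $\mu_p$.

If its codimension were zero, then $\mu_p$, being linearly reductive, would act trivially on the completed local ring at $E$. It would then act trivially on the integral scheme $M^s$, contrary to Lemmas \ref{lem:critical} and \ref{lem:example}. Hence each of these finitely many fixed loci has codimension at least two, and $K$ is normal. The last assertion follows from Lemma \ref{lem:type}.
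\end{proof}

\section{An application to O'Grady's manifolds}\label{sec:application}

To pass from O'Grady's singular spaces to his manifolds, we use the following standard form of Namikawa's smoothing argument \cite{Nam01}.

\begin{lemma}\label{lem:smoothing}
Let $Y\subset\PP^N_\CC$ be a normal projective variety, and let $\rho:Y'\to Y$ be a resolution such that $Y'$ is a projective hyperk\"ahler manifold with $b_2\geq4$. Some irreducible component of the Hilbert scheme of $\PP^N_\CC$ contains both $Y$ and a smooth variety deformation equivalent to $Y'$.
\end{lemma}
\begin{proof}
The line bundle $\rho^*\ms O(1)$ is big and nef, and so has positive Beauville--Bogomolov square. By the local Torelli theorem, there is a deformation $(\ms Y',\ms L)$ of $(Y',\rho^*\ms O(1))$ over a disc $\Delta$ whose very general fiber has Picard number one. We shrink $\Delta$ as needed. We have $\HH^1(Y',\rho^*\ms O(1))=0$ by Kawamata--Viehweg vanishing. The coordinate sections therefore extend, and define a morphism $\psi:\ms Y'\to\PP^N\times\Delta$.

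As $\omega_{Y'}$ is trivial, Grauert--Riemenschneider vanishing gives $R^1\rho_*\ms O_{Y'}=0$. By Nakayama's lemma, $R^1\psi_*\ms O_{\ms Y'}=0$. The restriction of $\psi_*\ms O_{\ms Y'}$ to the central fiber is thus $\rho_*\ms O_{Y'}=\ms O_Y$. Applying Nakayama's lemma again, we see that $\psi_*\ms O_{\ms Y'}$ is the structure sheaf of a closed subspace $\ms Y\subset\PP^N\times\Delta$. This subspace is flat over $\Delta$ and has central fiber $Y$.

A fiber of $\ms Y'$ with Picard number one is projective by Huybrechts' criterion \cite{Huy99}. On such a fiber $\ms L$ is nontrivial and globally generated, and hence ample. Thus $\psi$ is finite near this fiber, and so maps it isomorphically to the corresponding fiber of $\ms Y$. The image of $\Delta$ in the Hilbert scheme lies in a single irreducible component, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
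Let $X$ be any K3 surface over $k=\Fbar_2$, or any ordinary abelian surface. Choose an ample line bundle $L$ which is generic for the vector $(2,0,-2)$, and put
\[
w=\left(1,\ c_1(L),\ \tfrac12c_1(L)^2-1\right),\qquad v=2w.
\]
Then $w^2=2$, and $L$ is $v$-generic. Let $Y$ be $M_L(X,v)$ in the K3 case and $K_L(X,v)$ in the abelian case. By Corollary \ref{cor:normal} and Theorem \ref{thm:abelian}, $Y$ is a normal projective variety of dimension 10 or 6.

We apply Lemma \ref{lem:type} with $s=0$ and with $s=1$. By Theorems \ref{thm:base change} and \ref{thm:abelian}, we obtain lifts $\widetilde Y_0$ and $\widetilde Y_1$ of $Y$, whose geometric generic fibers belong to Mukai vectors of types $(2,1)$ and $(1,4)$. By Theorem \ref{thm:complex}(2), the geometric generic fiber of $\widetilde Y_1$ is a hyperk\"ahler manifold of type $\KK^{[5]}$ or $\Kum_3$. By Lemma \ref{lem:polarization}, there is an ample line bundle $\Theta$ on $Y$ which extends to both lifts. Replacing $\Theta$ by a power, we may assume that its extension to $\widetilde Y_0$ defines an embedding $\widetilde Y_0\subset\PP^N_R$.

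By Theorem \ref{thm:complex}(3) and Lemma \ref{lem:smoothing}, the geometric generic fiber of $\widetilde Y_0$ lies on an irreducible component of the Hilbert scheme of $\PP^N_\CC$ which contains a manifold of type $\OG10$ or $\OG6$. The smooth members of this component form a connected open subset, and so all have this type. After enlarging $R$, the component is defined over the fraction field of $R$. Let $\ms H$ be its closure in the Hilbert scheme of $\PP^N_R$, with the reduced structure. It is integral and flat over $R$, and contains the point $[Y]$.

Let $h$ be a nonzero element of the local ring of $\ms H$ at $[Y]$ which vanishes on the locus of singular members. The element $\varpi h$ is not a zero divisor in the completion of this ring. The completion therefore has a one dimensional quotient domain in which $\varpi h\neq0$. This domain is finite over $R$, and its normalization is a DVR $R'$. Pulling back the universal family to $R'$, we obtain a lift $\widetilde Y_2\subset\PP^N_{R'}$ of $(Y,\Theta)$. Its geometric generic fiber is smooth, of type $\OG10$ or $\OG6$. After passing to a common extension of the base rings, $\widetilde Y_1$ and $\widetilde Y_2$ are the required lifts.
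\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two classes}]
By Theorem \ref{thm:main}, it remains to show that $\KK^{[n]}$ and $\Kum_n$ are not arithmetically equivalent for $n\geq2$. On a hyperk\"ahler manifold we have $\chi(N)=\mathrm{RR}(q(N))$ for every line bundle $N$, where $q$ is the Beauville--Bogomolov form and the polynomial $\mathrm{RR}$ depends only on the deformation type \cite{Huy99}. Suppose that two types meet in characteristic $p$. Comparing the Hilbert polynomials of the two lifts gives $\mathrm{RR}_1(q_1t^2)=\mathrm{RR}_2(q_2t^2)$ for some $q_1,q_2>0$. Hence $\mathrm{RR}$, up to a positive rescaling of its variable, is invariant under arithmetic equivalence. For $\KK^{[n]}$ and $\Kum_n$ these polynomials are
\[
\binom{q/2+n+1}{n}\qquad\text{and}\qquad(n+1)\binom{q/2+n}{n}
\]
(see \cite{RO24} and the references there). The ratio of the largest to the smallest absolute value of a root is $(n+1)/2$ for the first and $n$ for the second. These differ when $n\geq2$.
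\end{proof}

Finally, we record that the singular moduli spaces are joined to the same two series.

\begin{corollary}\label{cor:chain}
Let $Y$ be as in Theorem \ref{thm:complex}, with Mukai vector of type $(m,d)$. In the abelian case, assume that $m^2d\geq3$. Then $Y$ can be transformed into a hyperk\"ahler manifold, of type $\KK^{[m^2d+1]}$ in the K3 case and $\Kum_{m^2d-1}$ in the abelian case, by finitely many steps of the following two kinds:
\begin{enumerate}
\item a locally trivial deformation over $\CC$;
\item the replacement of one lift of a polarized normal projective variety over $\Fbar_p$ by another, where $p$ divides $m$.
\end{enumerate}
One step of the second kind is enough for each prime dividing $m$.
\end{corollary}
\begin{proof}
Let $p^s$ be the exact power of a prime $p$ dividing $m$. Choose a K3 surface, respectively an ordinary abelian surface, over $\Fbar_p$. Choose $w$ of rank one with $w^2=2d$, and $L$ as in Situation \ref{sit}. We apply Lemma \ref{lem:type} with the exponents $0$ and $s$. By Theorems \ref{thm:base change} and \ref{thm:abelian} and Lemma \ref{lem:polarization}, we obtain a polarized normal variety with lifts of types $(m,d)$ and $(m/p^s,p^{2s}d)$. By Theorem \ref{thm:complex}(4), $Y$ is related to the first of these by locally trivial deformations. Repeating this for the remaining primes, we arrive at type $(1,m^2d)$, and conclude by Theorem \ref{thm:complex}(2).
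\end{proof}

\end{document}
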